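\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{setting}[theorem]{Main Setting}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title[Kobayashi hyperbolicity in homogeneous varieties]{Kobayashi hyperbolicity of almost all hypersurfaces in homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in a rational homogeneous variety of sufficiently large dimension, almost every ample hypersurface either contains a line or is Kobayashi hyperbolic. This determines the exact range of multidegrees in which Kobayashi's conjecture holds, in the sense of measure, for these varieties. The same proof gives the optimal bound $2D-2$ for hypersurfaces in any projective manifold of large dimension $D$ cut out by quadrics.
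\end{abstract}

\maketitle

\section{Introduction}

By Brody's theorem \cite{Bro}, a compact complex manifold $X$ is \emph{Kobayashi hyperbolic} exactly when every holomorphic map $\C\to X$ is constant. If such an $X$ is projective, then it is \emph{algebraically hyperbolic}: for some $\epsilon>0$, all its integral curves satisfy $2g(C)-2\ge\epsilon\deg C$, where $g$ is the geometric genus. Demailly, who proved this implication, asked for the converse.

\begin{conjecture}[Demailly \cite{Dem}]\label{conj}
An algebraically hyperbolic projective manifold is Kobayashi hyperbolic.
\end{conjecture}

Hypersurfaces are the basic test case, and for them the algebraic side is well understood. For $n\ge4$, a very general hypersurface of degree $d$ in $\P^n$ is algebraically hyperbolic if and only if $d\ge2n-2$, which is the range in which it has no lines. This combines work of Clemens \cite{Cle}, Ein \cite{Ein}, Voisin \cite{Voi}, Pacienza \cite{Pac}, Clemens and Ran \cite{ClR}, Yeong \cite{Yeo}, and Lou and Zhao \cite{LZ}.

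Now let $A$ be a rational homogeneous variety of dimension $D$. Let $H_1,\dots,H_m$ be the generators of its Picard group given by the fundamental weights, and write $K_A=\sum a_iH_i$. Building on Coskun and Riedl \cite{CR}, Mioranci \cite{Mio} proved for $D\ge4$ that a very general member of $|\sum d_iH_i|$ is algebraically hyperbolic if $d_i\ge D-a_i-2$ for all $i$. He showed that it contains a line if $d_i\le D-a_i-4$ for some $i$, and conjectured that the value $D-a_i-3$ suffices for algebraic hyperbolicity when $D\ge5$. Kwon and Seo \cite{KS} proved this conjecture when $A$ has Picard number one and corresponds to a long root.

On the analytic side, Kobayashi conjectured that generic hypersurfaces of high degree are hyperbolic. This was proved by Siu \cite{Siu} in $\P^n$ and by Brotbek \cite{Brb} in any projective manifold, and B\'erczi and Kirwan \cite{BK} obtained a polynomial bound in $\P^n$. These bounds are far above the threshold given by lines. Recently Guo, Hou, and Xie \cite{GHX} reached the threshold $2n-2$ for almost every hypersurface of $\P^n$ with $n$ large, and they report that a companion paper covers $n\ge13$.

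In this paper we reach the threshold in all rational homogeneous varieties of large dimension. We need only two properties of the ambient variety.

\begin{setting}\label{setting}
Let $A\subset P=\P^{N_1}\times\dots\times\P^{N_m}$ be a smooth irreducible complex projective variety of dimension $D\ge\max(2,m)$, and let $H_1,\dots,H_m$ be the hyperplane classes. Fix integers $\nu\ge1$ and $0\le b_i\le D+1$ such that
\begin{itemize}
\item the ideal sheaf of $A$ is generated by multihomogeneous forms of total degree at most $\nu$;
\item for every map from a smooth projective curve $C$ to $A$, every subsheaf of $T_A|_C$ has degree at most $\sum b_i\,H_i\cdot C$.
\end{itemize}
A hypersurface of degree $(d_1,\dots,d_m)$ is the zero locus in $A$ of a form of that multidegree. ``Almost every'' refers to Lebesgue measure on the space of forms.
\end{setting}

\begin{theorem}\label{main}
There is a constant $d_*(\nu)$, depending only on $\nu$, with the following property. If $A$ is as in Main Setting~\ref{setting} and
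\[ d_i\ge\max\{D+b_i-3,\ d_*(\nu)\}\qquad\text{for all }i, \]
then almost every hypersurface of degree $(d_1,\dots,d_m)$ in $A$ is Kobayashi hyperbolic.
\end{theorem}

The constant does not depend on the degree, the codimension, or the Picard number of $A$. This uniformity makes the theorem sharp for homogeneous varieties.

\begin{theorem}\label{homogeneous}
Let $A$ be a rational homogeneous variety of dimension $D\ge2$, and let $d_1,\dots,d_m>0$. Assume that $D>d_*(2)$, or that $d_i\ge d_*(2)$ for all $i$. Then, for almost every $X\in|\sum d_iH_i|$, the following are equivalent:
\begin{enumerate}
\item $X$ is Kobayashi hyperbolic;
\item $X$ is algebraically hyperbolic;
\item $X$ contains no line;
\item $d_i\ge D-a_i-3$ for all $i$.
\end{enumerate}
\end{theorem}

Thus, with finitely many exceptions for $A$, Conjecture~\ref{conj} holds for almost every ample hypersurface of $A$, and so does the analytic form of Mioranci's conjecture. Without homogeneity we obtain the following bound, which is optimal for $A=\P^D$.

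\begin{corollary}\label{arbitrary}
Let $A\subset\P^N$ be a projective manifold of dimension $D\ge2$ cut out, as a scheme, by forms of degree at most $\nu$. If $d\ge\max\{2D-2,d_*(\nu)\}$, then almost every hypersurface section of $A$ of degree $d$ is Kobayashi hyperbolic.
\end{corollary}

These results have two limitations. The constant $d_*(\nu)$ is effective but very large, so small cases such as the sextic threefold are not covered. Also, we obtain a Euclidean open set of full measure, and we do not show that it contains a nonempty Zariski open set.

Our strategy is that of \cite{GHX}. One replaces entire curves by Taylor polynomials, and compares degree and volume through the coarea formula, in the spirit of Yomdin's quantitative Sard theorem \cite{Yom}. This deforms the polynomials along all but a bounded number of directions in the space of equations. That deformations of an entire curve lead to a contradiction was observed earlier by Debarre, Pacienza, and P\u aun \cite{DPP}.

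We add three ingredients. A weighted B\'ezout count bounds the number of lost directions independently of the degree and codimension of $A$ (Lemma~\ref{degree}). Multiplication by a form of low degree makes the lost directions harmless (Lemma~\ref{lost}). Finally, the resulting inequality is the ampleness of a line bundle on a Grassmann bundle, so the sub-mean value inequality finishes the proof. We use no result of \cite{GHX}.

\subsection*{Organization of the paper}
Section~\ref{s2} fixes notation and checks the Main Setting in our examples. Section~\ref{s3} proves a negativity statement for the tangent bundle of the universal hypersurface. Section~\ref{s4} deforms large discs and proves the results above. Section~\ref{s5} lists the bounds for the classical homogeneous varieties.

\section{Preliminaries}\label{s2}

\subsection{Setup}
A \emph{line of type $i$} is a line in a fiber $\P^{N_i}$ of $P$.

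\begin{lemma}\label{examples}
Main Setting~\ref{setting} holds in the following cases, for $D\ge2$:
\begin{enumerate}
\item $A$ is rational homogeneous, embedded by the systems $|H_i|$, with $\nu=2$ and $b_i=-a_i\ge2$;
\item $A\subset\P^N$ is smooth and cut out in degree at most $\nu$, with $b_1=D+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The multicone over $A$ is defined by quadrics \cite{KR}, and $m\le D$. As $T_A$ is globally generated, every quotient of $T_A|_C$ has nonnegative degree. Hence every subsheaf has degree at most $-K_A\cdot C$. The $i$-th Schubert curve is a line $\ell$ of type $i$, and the inclusions $T_\ell\subset T_A|_\ell\subset T_P|_\ell$ give $2\le-a_i\le D+1$.

(2) The bundle $T_{\P^N}(-1)|_C$ is globally generated of degree $H_1\cdot C$. So a subsheaf of $T_{\P^N}|_C$ of rank $q$ has degree at most $(q+1)H_1\cdot C$.
\end{proof}

Until the end of the proof of Theorem~\ref{main}, $A$ is as in Main Setting~\ref{setting} and $d_i\ge D+b_i-3$ for all $i$. Put
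\[ H=\sum H_i,\qquad L=\sum d_iH_i,\qquad d=\min_i d_i. \]
We assume that $d$ is large in terms of $\nu$ alone. In particular $d\ge\nu$ and $D\le d+3\le2d$.

For a line bundle $B$ on $P$ write $S(B)=H^0(P,B)$, and let $V=S(L)$. Let $V^\circ\subset V$ be the Zariski open set of forms $F$ that cut out a smooth hypersurface $X_F\subset A$. The universal hypersurface $\cX\subset A\times V$ has tangent spaces
\begin{equation}\label{tangent}
T_{(x,F)}\cX=\{(\xi,G)\in T_xA\oplus V:\ dF(\xi)+G(x)=0\}.
\end{equation}

\begin{lemma}\label{nolines}
For general $F$, the hypersurface $X_F$ contains no line.
\end{lemma}

\begin{proof}
Let $\ell\subset A$ be a line of type $i$. The sum of the nonnegative summands of $T_A|_\ell$ has rank at most $D$ and degree at most $b_i$. Thus $h^0(N_{\ell/A})=h^0(T_A|_\ell)-3\le D+b_i-3\le d_i$. So the lines of type $i$ form a family of dimension at most $d_i$, and each imposes $d_i+1$ conditions on $F$.
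\end{proof}

\subsection{Slopes of Lazarsfeld--Mukai bundles}
By the \emph{slopes} of a vector bundle on a smooth projective curve we mean the slopes of its Harder--Narasimhan factors, each repeated according to its rank. We use the following standard facts.
\begin{itemize}
\item A map from a bundle with all slopes $\ge\alpha$ to a bundle with all slopes $<\alpha$ is zero.
\item A quotient sheaf of rank $q$ has degree at least the sum of the $q$ smallest slopes.
\item If $E$ has rank two and slopes $\alpha\ge\beta$, then $\Sym^pE$ has slopes $j\alpha+(p-j)\beta$ for $0\le j\le p$.
\end{itemize}

For a globally generated line bundle $B$ on $P$, let $M_B$ be the kernel of the evaluation map $S(B)\otimes\cO_P\to B$. The ideal of a point of $P$ is generated by linear forms. Hence, for $B$ ample, multiplication gives a surjection
\begin{equation}\label{mult}
\bigoplus_i M_{H_i}\otimes S(B-H_i)\longrightarrow M_B.
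\end{equation}
On a curve $C\to P$, the bundle $M_B|_C$ has degree $-B\cdot C$. It lies in a trivial bundle, so all its slopes are in $[-B\cdot C,0]$.

\section{Scroll method for the universal hypersurface}\label{s3}

In this section $F\in V^\circ$, the hypersurface $X=X_F$ contains no line, and $C\to X$ is a nonconstant map from a smooth connected projective curve. All bundles are pulled back to $C$. Write
\[ t_i=H_i\cdot C,\qquad h=H\cdot C,\qquad\lambda=L\cdot C, \]
and order the factors so that $t=t_1$ is the largest $t_i$. Then $t\le h\le\lambda/d$.

A very negative quotient of a Lazarsfeld--Mukai bundle determines a line through each point of $C$. This idea is due to Voisin \cite{Voi} and underlies the scroll method of \cite{CR,Mio}. We use it in the following form.

\begin{lemma}\label{scroll}
Let $0\le s\le d/2$ be an integer, and let $Q$ be a quotient sheaf of $M_{L-sH}$ of rank $q$. Then $\deg Q\ge-qt$. If moreover $d_1\le3D$ and $t_i\le t/2$ for all $i\ne1$, then
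\[ \deg Q\ge-\tfrac{11}{12}\,qt-\tfrac1{24}\,Dt. \]
\end{lemma}

\begin{proof}
By \eqref{mult}, all slopes of $M=M_{L-sH}$ are at least $-t$. This proves the first claim. For the second, it suffices to show that at most $D/2$ slopes of $M$ are less than $-11t/12$. Let $M^-$ be the Harder--Narasimhan quotient of $M$ formed by these slopes, and assume $M^-\ne0$.

Since $M_{H_1}$ has degree $-t$ and nonpositive slopes, at most one of its slopes is less than $-t/2$. Let $I\subset M_{H_1}$ be the subbundle formed by the other slopes. Under \eqref{mult}, the copies of $I$ and of $M_{H_i}$ for $i\ne1$ map to zero in $M^-$. Therefore $I\neq M_{H_1}$, and $E=(S(H_1)\otimes\cO_C)/I$ is a globally generated bundle of rank two. It defines a line of type $1$ through the image of each point of $C$.

Let $\eta=\deg E$ and $\Lambda=\ker(E\to H_1)$, so that $\deg\Lambda=\eta-t$. The slopes of $E$ satisfy $\eta\ge\alpha\ge\eta/2$ and $\beta\ge0$. Dividing $M$ by the images of the copies of $I$ and $M_{H_i}$ above amounts to restricting forms to the lines. Hence $M^-$ is a quotient of
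\begin{equation}\label{online}
\Lambda\otimes\Sym^{d_1-s-1}E\otimes\cO_C\Big(\sum_{i\ne1}(d_i-s)H_i\Big).
\end{equation}

Since $d\ge\nu$, the variety $X$ is cut out in $P$ by forms in $V$. It contains no line, so one of these forms restricts to a nonzero section of the bundle \eqref{online} taken with $s=0$. The largest slope of that bundle is therefore nonnegative. With $\lambda'=\sum_{i\ne1}d_it_i$, this gives
\[ t\le d_1\eta+\lambda'\le3D\eta+\lambda'. \]
For our given $s$, the slope of \eqref{online} with index $j\ge0$ is at least $-t+\eta+j\eta/2+\lambda'/2$. When $j\ge\lfloor D/2\rfloor$, this is at least
\[ -t+\frac{D\eta}4+\frac{\lambda'}2\ge-t+\frac{3D\eta+\lambda'}{12}\ge-\frac{11}{12}\,t. \]
The subbundle formed by the slopes that are at least $-11t/12$ maps to zero in $M^-$. Thus $\rk M^-\le D/2$.
\end{proof}

In Section~\ref{s4} we will be able to deform only along a subspace $V'\subset V$, about which we know nothing except its codimension. The next lemma reduces this situation to a complete linear system. Set
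\[ c=d^{5/4},\qquad\delta=d^{-1/3},\qquad r=\lceil2/\delta\rceil. \]
Call $V'$ \emph{admissible} if either $V'=V$, or $\codim V'\le c$ and every integral curve in $X$ has $H$-degree greater than $r$.

\begin{lemma}\label{lost}
Let $V'$ be admissible, and let $\cK\subset M_L\cap(V'\otimes\cO_C)$ be a subsheaf of rank at least $\dim V'-D$. Then there are an integer $0\le s\le3d^{2/3}$ and a quotient sheaf $Q$ of $M_{L-sH}$, of rank at most $D+\delta c$, such that
\[ \deg\cK\le-\lambda+sh+\delta(c+D)h-\deg Q. \]
\end{lemma}

\begin{proof}
If $V'=V$, take $s=0$ and $Q=M_L/\cK$. Otherwise, consider pairs $(j,\gamma)$, where $j$ is an integer with $0\le j\le1/\delta+1$ and $\gamma\in S(jrH)$ does not vanish identically on $C$. For such a pair put
\[ V_\gamma=S(L-jrH),\qquad V'_\gamma=\{G\in V_\gamma:\gamma G\in V'\},\qquad c_\gamma=\dim V_\gamma/V'_\gamma\le c. \]
Choose the pair that minimizes $c_\gamma+j\delta c$. Comparison with $(0,1)$ shows that $j\le1/\delta$. Put $s=jr$, which is at most $3d^{2/3}$.

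Let $\cK_\gamma\subset V_\gamma\otimes\cO_C$ be the preimage of $\cK$ under multiplication by $\gamma$. It lies in $M_{L-sH}$, because $\gamma|_C\ne0$. It also lies in $V'_\gamma\otimes\cO_C$, with corank at most $D$. The sheaf $\cK/\gamma\cK_\gamma$ embeds in the trivial bundle $(V/\gamma V_\gamma)\otimes\cO_C$, so $\deg\cK\le\deg\cK_\gamma$. Thus $\widetilde Q=M_{L-sH}/\cK_\gamma$ has rank at most $D+c_\gamma$, and
\begin{equation}\label{Kbound}
\deg\cK\le-\lambda+sh-\deg\widetilde Q.
\end{equation}

Let $J\subset M_{rH}$ be the subbundle formed by the slopes that are at least $-\delta h$. Since $\deg M_{rH}=-rh$, a fiber $J_z$ has codimension at most $1+r/\delta$ in $S(rH)$. On the other hand, the image of $C$ in the Segre embedding projects birationally onto a plane curve of degree greater than $r$. So the forms vanishing on $C$ have codimension at least $\binom{r+2}2>1+r/\delta$ in $S(rH)$. Hence some $\gamma'\in J_z$ does not vanish identically on $C$. The pair $(j+1,\gamma\gamma')$ is allowed, and minimality gives
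\[ c_{\gamma\gamma'}\ge c_\gamma-\delta c. \]

Let $Q_0$ be the image of the first of the maps
\[ J\otimes S(L-sH-rH)\longrightarrow\widetilde Q\longrightarrow(V_\gamma/V'_\gamma)\otimes\cO_C. \]
At $z$, the image of the composite contains the image of $\gamma'S(L-sH-rH)$, which has dimension $c_{\gamma\gamma'}$. Therefore $\rk Q_0\ge c_\gamma-\delta c$, and $Q=\widetilde Q/Q_0$ has rank at most $D+\delta c$. By the definition of $J$,
\[ \deg Q_0\ge-\delta h\rk Q_0\ge-\delta(c+D)h. \]
Substituting in \eqref{Kbound} proves the lemma.
\end{proof}

\begin{theorem}\label{negativity}
Let $V'$ be admissible. Let $\Gamma\subset T_\cX|_C$ be a subsheaf of rank at least $\dim V'$ that is contained in $T_A|_C\oplus(V'\otimes\cO_C)$. Then
\[ \deg\Gamma\le-\tfrac1{50}\,L\cdot C. \]
\end{theorem}

\begin{proof}
Write $o(\lambda)$ for a quantity bounded in absolute value by $\lambda$ times a function of $d$ alone that tends to zero as $d\to\infty$. Since $h\le\lambda/d$, the quantities $d^{2/3}h$ and $\delta(c+D)h$ are $o(\lambda)$.

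Put $\mu=\sum(d_i-b_i)t_i$. We have
\[ d_i-b_i\ge\max(D-3,\ d_i-D-1)\ge(d_i-4)/2, \]
and therefore
\begin{equation}\label{mu}
\mu\ge Dh-o(\lambda),\qquad\mu\ge\lambda/2-o(\lambda).
\end{equation}

Let $\cK$ be the kernel of $\Gamma\to T_A|_C$. By \eqref{tangent}, it satisfies the hypotheses of Lemma~\ref{lost}. The image of $\Gamma$ in $T_A|_C$ has degree at most $\sum b_it_i$. With $Q$ as in that lemma, we get
\[ \deg\Gamma\le-\mu-\deg Q+o(\lambda). \]
We claim that $-\deg Q\le\frac{23}{24}\mu+o(\lambda)$.

\textbf{Case 1.} Suppose that $t_i>t/2$ for some $i\ne1$, or that $d_1>3D$. In the first situation $h\ge3t/2$, and in the second $\mu\ge(2D-1)t$. In both, $Dt\le\frac23\mu+o(\lambda)$. The first bound of Lemma~\ref{scroll} gives $-\deg Q\le Dt+o(\lambda)$, and the claim follows.

\textbf{Case 2.} Otherwise, the second bound of Lemma~\ref{scroll} gives $-\deg Q\le\frac{23}{24}Dt+o(\lambda)$. The claim follows from \eqref{mu}.

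Hence $\deg\Gamma\le-\mu/24+o(\lambda)\le-\lambda/48+o(\lambda)$. This is at most $-\lambda/50$ for large $d$.
\end{proof}

\begin{corollary}\label{nosmall}
For very general $F$, every subspace $V'\subset V$ of codimension at most $d^{5/4}$ is admissible.
\end{corollary}

\begin{proof}
By Lemma~\ref{nolines}, $X_F$ contains no line. Let $C$ be the normalization of an integral curve in $X_F$, and let $g$ be its genus. The integral curves in the fibers of $\cX\to V$ are parametrized by countably many smooth varieties over which they admit a simultaneous normalization. A very general $F$ is a regular value of each of the resulting maps to $V$.

After slicing, we obtain a smooth family of curves $\mathcal Y\to U$, with $U$ \'etale over $V$, and a map $\mathcal Y\to\cX$ that extends $C\to X_F$. The bundle $T_{\mathcal Y}|_C$ has rank $\dim V+1$ and degree $2-2g$, and it injects into $T_\cX|_C$. Theorem~\ref{negativity} with $V'=V$ gives $2g-2\ge dh/50$. Plane projection gives $2g-2\le h(h-3)$. Thus $h>d/50>r$.
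\end{proof}

\section{Entire curves in hypersurfaces}\label{s4}

Fix the absolute constants
\[ \epsilon=10^{-4},\qquad\rho=1-\epsilon,\qquad\rho'=1-\epsilon/2. \]
Fix also equally spaced points $z_1,\dots,z_M$ on the circle $|z|=\rho$. We take $M$ so large that the average of their Poisson kernels for the disc $|z|\le\rho'$, each normalized to have mean one, is at least $1/2$ everywhere.

Give $V$ the Hermitian norm for which evaluation at $x=(x_1,\dots,x_m)\in\prod\C^{N_i+1}$ has norm $\|\ev_x\|=\prod\|x_i\|^{d_i}$. For a holomorphic map $f=(f_1,\dots,f_m)$ into $\prod\C^{N_i+1}$, define the subharmonic function
\[ u_f=\frac1d\sum_i d_i\log\|f_i\|=\frac1d\log\|\ev_f\|. \]
Polynomials in $z$ carry the $\ell^2$ norm of their coefficients.

In this section $A$ and $L$ are fixed and an integer $T$ tends to infinity. The symbols $O$ and $o$ refer to this limit, and their implied constants may depend on $A$ and $L$.

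\subsection{Large discs}

\begin{lemma}\label{discs}
Suppose that $F\in V^\circ$ and that $X_F$ is not hyperbolic. Then, for infinitely many integers $T$, there is a holomorphic map $g$ from the unit disc to $\prod(\C^{N_i+1}\setminus0)$, lifting a disc in $X_F$, such that
\[ \|g_i\|\le1,\qquad u_g\ge-9T,\qquad u_g(0)\le1-T,\qquad\frac1M\sum_lu_g(z_l)\ge-4\epsilon T. \]
\end{lemma}

\begin{proof}
By \cite{Bro}, there is a nonconstant map $\varphi\colon\C\to X_F$ with bounded derivative. Let $\omega_L$ be the Fubini--Study Chern form of $L$, and set
\[ \tau(a,R)=\frac1d\int_\C\log^+\frac R{|z-a|}\;\varphi^*\omega_L,\qquad\tau^*(R)=\sup_a\tau(a,R). \]
The function $\tau^*$ is convex in $\log R$, tends to infinity, and grows at most quadratically. Maximizing $\tau^*(s)/s^3$ on half-lines gives arbitrarily large $R$ such that
\[ \tau^*(s)\le\Big(\frac s{\rho R}\Big)^3\tau^*(\rho R)\qquad\text{for all }s\ge\rho R. \]
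Choose $a$ with $\tau(a,\rho R)\ge\rho\,\tau^*(\rho R)$, and put $\tau=\tau(a,R)$. Then
\[ \tau(a,\rho R)\ge\rho^4\tau\ge(1-4\epsilon)\tau,\qquad\tau^*(2R)\le8\rho^{-4}\tau\le9\tau. \]

Lift $z\mapsto\varphi(a+Rz)$ to a map $g$. Multiplying each $g_i$ by a nonvanishing holomorphic function, we arrange that $\|g_i\|=1$ on the unit circle. Then $-u_g$ is the Green potential of the pullback of $\omega_L/d$. In particular $u_g(0)=-\tau$, and the mean of $u_g$ on $|z|=\rho$ is $\tau(a,\rho R)-\tau\ge-4\epsilon\tau$. The Green function of the disc is at most $\log(2/|z-w|)$, so $u_g\ge-\tau^*(2R)\ge-9\tau$.

After a rotation, the average of $u_g$ over the $z_l$ is at least its mean on $|z|=\rho$. Take $T=\lceil\tau\rceil$.
\end{proof}

\subsection{A variety of approximate discs}
Choose finitely many forms $q$ of total degree at most $\nu$ that generate the ideal sheaf of $A$. Put
\[ \kappa=\lceil200\nu/\epsilon\rceil,\qquad k=\kappa T. \]
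Consider tuples $(F,f,y,y_*,w)$ of the following kind. We have $F\in V^\circ$, $y_*\in V^{\otimes M}$, and $w\in V^*$. The entries $f(z)$ and $y(z)$ are polynomials of degree at most $dk$, with values in $\prod\C^{N_i+1}$ and $V$ respectively. Let $\cG_T$ be defined by the equations
\begin{align}
q(f(z))&\equiv0\pmod{z^{k+1}}\quad\text{for all }q,\label{e1}\\
F(f(z))&\equiv0\pmod{z^{dk+1}},\label{e2}\\
y(z)(f(z))&\equiv e^{-36dT}\pmod{z^{dk+1}},\label{e3}\\
y_*(f(z_1),\dots,f(z_M))&=e^{-4\epsilon MdT},\label{e4}\\
w&=e^{dT}\ev_{f(0)}.\label{e5}
\end{align}
The equations of $A$ are imposed to a much lower order than the equation $F$. The variables $y,y_*,w$ will retain the last three inequalities of Lemma~\ref{discs}.

\begin{lemma}\label{degree}
The variety $\cG_T$ is irreducible of dimension $O(T)$. It is smooth over $V^\circ$, and its fibers are closed in the ambient affine space. For large $T$, its closure satisfies
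\[ \log\deg\overline{\cG_T}\le(3\kappa\,d\log d)\,T. \]
\end{lemma}

\begin{proof}
Equation \eqref{e3} forces $f_i(0)\ne0$ for all $i$. Let $\widehat A\subset\prod(\C^{N_i+1}\setminus0)$ be the multicone over $A$. It is smooth of dimension $D'=D+m\le2D$. Through order $k$, equations \eqref{e1} and \eqref{e2} say that $f$ is a $k$-jet of the smooth multicone over $X_F$.

For $j>k$, the coefficient of $z^j$ in \eqref{e2} is affine linear in the $j$-th coefficient of $f$, with linear part $dF_{f(0)}\ne0$. Equation \eqref{e3} is a triangular linear system of full rank in $y$. Equation \eqref{e4} is a nontrivial linear equation in $y_*$ where all $f_i(z_l)\ne0$, and it has no solution elsewhere. So $\cG_T$ is obtained from the universal multicone over $V^\circ$ by taking affine bundles and open subsets. Its fibers are closed because they are defined by polynomial equations. It remains to bound the degree.

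Choose an affine open set $U\subset\widehat A$ with an \'etale map $U\to\C^{D'}$, and fix a closed embedding of $U$ in an affine space. A $k$-jet of $U$ is given by its base point $x$ and by the Taylor coefficients $p_1,\dots,p_k\in\C^{D'}$ of its image. Give the entries of $p_j$ weight $j$.

By the chain rule, for $j\le k$ the $j$-th coefficient of $f$ is a polynomial of weight $j$ in these entries. Its coefficients are derivatives of order at most $j$, in the \'etale coordinates, of fixed regular functions on $U$. Each derivative raises the degree in $x$ by at most a constant, so these coefficients have degree $O(T)$ in $x$. Give weight $k$ to the remaining coefficients of $f$ and to all coefficients of $y$ and $y_*$. Let $n_1$ be the number of these remaining variables.

The degree is the number of points of $\cG_T$ on a general affine subspace of complementary dimension. All these points have $x\in U$. They are isolated solutions, in $U\times V\times\C^{D'k+n_1}$, of a square system consisting of
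\begin{itemize}
\item the $2dk+2$ equations \eqref{e2} and \eqref{e3}, of weight at most $(d+1)k$;
\item equation \eqref{e4}, of weight $O(k)$;
\item the equations of the subspace, of weight at most $k$.
\end{itemize}
All equations have degree $O(T)$ in $(x,F)$.

Replace each variable of weight $j$ by the $j$-th power of a new variable. This is a finite flat cover of degree $(k!)^{D'}k^{n_1}$, and it turns weights into degrees. Apply B\'ezout's inequality for isolated solutions, counted with multiplicity, on $\overline{U\times V}\times\P^{D'k+n_1}$; see \cite[\S12.2]{Ful}. The first factor is fixed, so it contributes only a power of $T$. We obtain
\[ \deg\overline{\cG_T}\le T^{O(1)}(d+1)^{2dk+2}\,\frac{k^{D'k+n_1}}{(k!)^{D'}k^{n_1}}\le T^{O(1)}(d+1)^{2dk+2}e^{D'k}. \]
Since $D'\le4d$ and $d$ is large, the lemma follows.
\end{proof}

\begin{lemma}\label{reference}
There is a constant $C_0=C_0(A,L)$ with the following property. If $F\in V^\circ$ and $X_F$ is not hyperbolic, then for infinitely many $T$ the fiber of $\cG_T$ over $F$ has a point of norm at most $C_0+\|F\|$.
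\end{lemma}

\begin{proof}
Take $T$ large and $g$ as in Lemma~\ref{discs}. Let $f$ be the Taylor polynomial of $g$ of order $dk$. Then each $f_i$ has norm at most one, and \eqref{e1} and \eqref{e2} hold. The vector $w$ given by \eqref{e5} has norm at most $e^d$.

We use the corona theorem in the following form \cite[Ch.~VIII, \S2]{Gar}. If a holomorphic map $v$ from the disc to $\C^N$ satisfies $\theta\le\|v\|\le1$, then there is a holomorphic $v'$ with $v'\cdot v=1$ and $\|v'\|\le C_N\theta^{-4}$. Apply this to $v=\ev_g$ with $\theta=e^{-9dT}$. The Taylor polynomial $y$ of $e^{-36dT}v'$ has bounded norm and satisfies \eqref{e3}.

Finally, $\log\|g_i\|\ge u_g\ge-9T$, while $\|f(z_l)-g(z_l)\|=O(\rho^{dk})=o(e^{-9T})$. Hence $u_f(z_l)=u_g(z_l)+o(1)$. So the tensor $\bigotimes_l\ev_{f(z_l)}$ has norm at least $\frac12e^{-4\epsilon MdT}$, and \eqref{e4} has a solution of norm at most $2$.
\end{proof}

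\subsection{Deforming the discs}
The next lemma is the degree and volume comparison of \cite[\S2.4]{GHX}, applied to $\cG_T$.

\begin{lemma}\label{sard}
Let $\mathcal E\subset V^\circ$ be a compact set of positive measure such that no $X_F$ with $F\in\mathcal E$ is hyperbolic. Then, for infinitely many $T$, there exist
\begin{itemize}
\item a point of $\cG_T$ of norm $O(T)$ lying over some $F_T\in\mathcal E$;
\item a subspace $V_T\subset V$ of codimension at most $d^{5/4}$;
\item a linear lift of $V_T$ to the tangent space of $\cG_T$ at that point, of operator norm at most $e^{\epsilon T}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C_1=C_0+\max_{\mathcal E}\|F\|$. Let $\mathcal E_T\subset\mathcal E$ be the compact set over which $\cG_T$ has a point of norm at most $C_1$. By Lemma~\ref{reference} and the Borel--Cantelli lemma, the measures $|\mathcal E_T|$ have infinite sum. So $|\mathcal E_T|\ge T^{-2}$ for infinitely many $T$. Fix a large such $T$, and put
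\[ n=\dim\cG_T,\qquad v=\dim V,\qquad R=nC_1=O(T). \]

We use two standard volume bounds \cite[\S15]{Chi}. An affine variety of dimension $n$ and degree $\Delta$ has volume at most $\Delta\pi^nR^{2n}/n!$ in a ball of radius $R$. A closed analytic set of pure dimension $n$ through the center of that ball has volume at least $\pi^nR^{2n}/n!$ in it.

Let $\mathbb B$ be the ball of radius $R$ about the origin. It contains the ball of radius $R(1-1/n)$ about any point of norm at most $C_1$, and $(1-1/n)^{2n}\ge1/16$. So each fiber over $\mathcal E_T$ has volume at least
\[ \frac{\pi^{n-v}R^{2(n-v)}}{16\,(n-v)!} \]
in $\mathbb B$.

Let $s_1,\dots,s_v\in(0,1]$ be the singular values of the differential of $\cG_T\to V$. By the coarea formula, the integral of $\prod s_j^2$ over the part of $\cG_T\cap\mathbb B$ above $\mathcal E_T$ equals the integral over $\mathcal E_T$ of these fiber volumes. Hence, at some point of this part,
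\[ \prod_js_j^2\ge\frac{|\mathcal E_T|}{16\pi^vR^{2v}\deg\overline{\cG_T}}\ge\exp\big(-(4\kappa\,d\log d)\,T\big). \]
At this point, at most $2\kappa\epsilon^{-1}d\log d$ of the $s_j$ are less than $e^{-\epsilon T}$. This number is at most $d^{5/4}$ once $d$ is large in terms of $\nu$. Let $V_T$ be spanned by the other singular directions.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The set of $F\in V^\circ$ for which $X_F$ is not hyperbolic is closed in $V^\circ$ by \cite{Bro}. Suppose that it has positive measure. Then it contains a compact set $\mathcal E$ of positive measure whose members satisfy Lemma~\ref{nolines} and Corollary~\ref{nosmall}.

Apply Lemma~\ref{sard}. Along a subsequence, $F_T\to F\in\mathcal E$, and $V_T$ has constant dimension and converges to a subspace $V'$. This subspace is admissible for $X_F$. Let $f,y$ be the polynomials at the chosen point of $\cG_T$, and put $u=u_f$. For $G\in V_T$, let $\dot f_G$ be the $f$-component of the lift of $G$. On the closed unit disc,
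\begin{equation}\label{upper}
\|f\|+\|y\|\le e^{o(T)},\qquad\|\dot f_G\|\le e^{\epsilon T+o(T)}\|G\|.
\end{equation}

\textbf{Step 1. The discs are large.}
Equations \eqref{e4} and \eqref{e5} give $\frac1M\sum u(z_l)\ge-4\epsilon T-o(T)$ and $u(0)\le-T+o(T)$. By \eqref{upper}, $u$ becomes nonpositive after subtracting a constant that is $o(T)$. Apply the Poisson inequality at each $z_l$ and average. By the choice of $M$, the mean $\bar u$ of $u$ on $|z|=\rho'$ satisfies the second of the inequalities
\begin{equation}\label{large}
u(0)\le-T+o(T),\qquad\bar u\ge-8\epsilon T-o(T).
\end{equation}

From now on $|z|\le\rho'$. Then $|z|^k\le e^{-100\nu T}$ and $|z|^{dk}\le e^{-100dT}$. The Schwarz lemma applied to \eqref{e3} gives $|y(f)|\ge\frac12e^{-36dT}$, so $u\ge-37T$. Since $\log\|f_j\|\le o(T)$ for all $j$ and $d_i\ge d$, we deduce
\begin{equation}\label{lower}
\log\|f_i\|\ge u-o(T)\ge-38T.
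\end{equation}
In particular, $f$ defines a holomorphic disc $x(z)$ in $P$. The polynomials $\dot f_G$ define linear maps
\[ \Psi_z\colon V_T\longrightarrow T_{x(z)}P \]
that depend holomorphically on $z$. In the Fubini--Study metric, \eqref{upper} and \eqref{lower} give
\begin{equation}\label{psi}
\log^+\|\Psi_z\|\le\epsilon T-u(z)+o(T).
\end{equation}

\textbf{Step 2. The graphs of the $\Psi_z$ are almost tangent to $\cX$.}
Let $\|G\|\le1$. Put $\hat x_i=f_i/\|f_i\|$ and $\xi_i=(\dot f_G)_i/\|f_i\|$, so that $\|\xi\|\le e^{39T}$. Differentiating \eqref{e1} and \eqref{e2} along the lift of $G$ shows that $dq_f(\dot f_G)$ is divisible by $z^{k+1}$, and that $G(f)+(dF_T)_f(\dot f_G)$ is divisible by $z^{dk+1}$. Apply the Schwarz lemma, and normalize using \eqref{lower} and $u\ge-37T$. For large $T$ we get
\[ |q(\hat x)|+|dq_{\hat x}(\xi)|\le e^{-61\nu T},\qquad|F_T(\hat x)|+|G(\hat x)+(dF_T)_{\hat x}(\xi)|\le e^{-62dT}. \]

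Identify $T_xP$ with $\bigoplus\hat x_i^\perp$. Then $\Psi_zG$ is obtained by removing from each $\xi_i$ its component along $\hat x_i$. By Euler's formula, this changes the two derivatives by $O(e^{39T})$ times $|q(\hat x)|$ and $|F_T(\hat x)|$ respectively. Therefore the four quantities
\begin{equation}\label{almost}
q(\hat x),\qquad F_T(\hat x),\qquad dq_{\hat x}(\Psi_zG),\qquad G(\hat x)+(dF_T)_{\hat x}(\Psi_zG)
\end{equation}
tend to zero, uniformly for $|z|\le\rho'$ and $\|G\|\le1$.

Let $Y\to P$ be the Grassmann bundle of subspaces of $T_P\oplus V$ of dimension $\dim V'$, and let $\mathcal S$ be its tautological bundle. Consider the closed algebraic subset
\[ W=\{(x,\Gamma)\in Y:\ x\in X_F,\ \ \Gamma\subset T_{(x,F)}\cX\cap(T_xP\oplus V')\}. \]
The graphs $\Gamma_z=\{(\Psi_zG,G):G\in V_T\}$ define a holomorphic disc in $Y$. A unit vector of $\Gamma_z$ has $\|G\|\le1$. So by \eqref{almost}, every limit point of these discs as $T\to\infty$ lies in $W$. Since $Y$ is compact, the discs eventually lie in any given neighborhood of $W$.

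\textbf{Step 3. A determinant of small growth.}
For an orthonormal basis $(G_j)$ of $V_T$, the product $\sigma=\bigwedge_j(\Psi_zG_j,G_j)$ is a nowhere vanishing holomorphic section of $\det\mathcal S$ along the disc. Its norm satisfies
\[ \|\sigma\|^2=\det(1+\Psi_z^*\Psi_z)\ge1. \]

At points close to $A$, the map $(dq)_q$ is bounded below, by a fixed positive constant, on some subspace of $T_xP$ of codimension $D$. If $\Psi_z$ had $D+1$ singular values greater than one, this subspace would contain a vector $\Psi_zG$ with $\|\Psi_zG\|\ge\|G\|=1$. For large $T$ this contradicts \eqref{almost}. So at most $D$ singular values exceed one, and \eqref{psi} yields
\begin{equation}\label{sigma}
0\le\log\|\sigma\|\le D(\epsilon T-u)+o(T).
\end{equation}

\textbf{Step 4. The contradiction.}
The class $\det\mathcal S^*-\frac1{50}L$ is nef on $W$. For curves not contracted in $P$, this is Theorem~\ref{negativity}. For contracted curves, it holds because $\det\mathcal S^*$ is relatively ample. Moreover, $\det\mathcal S^*+jL$ is ample on $Y$ for large $j$. Taking a convex combination, we see that $\det\mathcal S^*-\frac1{100}L$ is ample on $W$.

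A class that is K\"ahler on a compact analytic subset has a smooth representative that is positive on a neighborhood of that subset \cite[Proposition~3.3]{DP}. Along our discs, $\log\|\sigma\|$ and $d\cdot u$ are potentials for the Chern forms of $\det\mathcal S^*$ and $L$. By Step 2, there is therefore a smooth function $\chi$ on $Y$, independent of $T$, such that
\[ \log\|\sigma(z)\|-\frac d{100}\,u(z)+\chi(x(z),\Gamma_z) \]
is subharmonic on $|z|\le\rho'$ for large $T$.

Compare its value at $0$ with its mean on $|z|=\rho'$. By \eqref{large} and \eqref{sigma},
\[ \frac d{100}\,T\le9\epsilon DT+\frac{8\epsilon d}{100}\,T+o(T)\le19\epsilon dT+o(T). \]
This is impossible, since $\epsilon=10^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homogeneous} and Corollary~\ref{arbitrary}]
The corollary follows from Theorem~\ref{main} and Lemma~\ref{examples}(2).

Let $A$ be rational homogeneous. By the Borel--Weil theorem, $H^0(A,L)$ is an irreducible representation, so restriction maps $V$ onto it. Thus ``almost every'' has the same meaning in both spaces. The implication (1)$\Rightarrow$(2) is Demailly's \cite{Dem}, and (2)$\Rightarrow$(3) is clear. If $d_i\le D-a_i-4$ for some $i$, then the general hypersurface contains a line \cite[Theorem~4.2]{Mio}. This is (3)$\Rightarrow$(4).

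Finally, (4) implies $d_i\ge D-1$ for all $i$. So under either hypothesis of the theorem, $d_i\ge d_*(2)$ for all $i$. Theorem~\ref{main} and Lemma~\ref{examples}(1) then give (1).
\end{proof}

\section{Examples}\label{sec:examples}\label{s5}

\subsection{Classical homogeneous varieties}
The dimensions and canonical classes of the following varieties are computed in \cite[\S5]{Mio}. Substituting them in Theorem~\ref{homogeneous} gives the exact thresholds.

\begin{theorem}
Let $A$ be one of the varieties below, with $D=\dim A>d_*(2)$. Almost every hypersurface of the given positive degree is Kobayashi hyperbolic if the stated inequality holds. Otherwise the general one contains a line.
\begin{enumerate}
\item \textbf{Grassmannian} $G(k,n)$: $\ d\ge k(n-k)+n-3$.
\item \textbf{Product} $\prod G(k_i,n_i)$: $\ d_i\ge\sum_jk_j(n_j-k_j)+n_i-3$ for all $i$.
\item \textbf{Orthogonal Grassmannian} $\mathrm{OG}(k,n)$, with $n\ge2k+3$:
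\[ d\ge\tfrac12k(2n-3k-1)+n-k-4. \]
\item \textbf{Symplectic Grassmannian} $\mathrm{SG}(k,n)$:
\[ d\ge\tfrac12k(2n-3k+1)+n-k-2. \]
\item \textbf{Flag variety} $F(k_1,\dots,k_m;n)$, with $k_0=0$ and $k_{m+1}=n$:
\[ d_i\ge\sum_{j=1}^mk_j(k_{j+1}-k_j)+k_{i+1}-k_{i-1}-3\qquad\text{for all }i. \]
\end{enumerate}
\end{theorem}

\subsection{Hypersurfaces over a number field}
A statement about very general hypersurfaces need not apply to any hypersurface defined over a number field. Ours applies to most hypersurfaces over $\mathbb Q(\sqrt{-1})$.

\begin{corollary}
In the situation of Theorem~\ref{main}, consider the forms whose coefficients are Gaussian integers of absolute value at most $R$. The proportion of them that define a smooth Kobayashi hyperbolic hypersurface tends to one as $R\to\infty$.
\end{corollary}

\begin{proof}
The remaining forms lie in a closed cone of measure zero in $V$. Its intersection with the unit polydisc is compact, so it has Jordan content zero. Hence the dilate of this intersection by $R$ contains $o(R^{2\dim V})$ lattice points.
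\end{proof}

\end{document}
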